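\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsthm}
\newcommand{\bd}{\partial}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{convention}{Conventions}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newtheorem{rem}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title{Fibered links up to crossing changes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two fibered links in a closed oriented $3$-manifold are joined by crossing changes through fibered links if and only if they are homotopic. The main step is a form of the Giroux correspondence in which trefoil plumbing replaces Hopf plumbing. We also classify open books up to trefoil and figure-eight plumbing, which corrects a statement of Giroux and Goodman about homology spheres.
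\end{abstract}

\section{Introduction}

An oriented link in a closed, connected, oriented $3$-manifold $M$ is \emph{fibered} if it bounds a page of an open book decomposition of $M$. Such a page is a \emph{fiber surface}, and the link can be rebuilt from one automorphism of it, the \emph{monodromy}. Most local changes to a link destroy this structure. The best known exception is Hopf plumbing \cite{Sta,Har1}, and the equivalence relation it generates is understood. Open books up to positive Hopf plumbing are contact structures \cite{Gir}, and open books up to Hopf plumbing of either sign are homology classes of plane fields \cite{GG}.

For crossing changes, attention has gone to a single step. In $S^3$, Scharlemann and Thompson \cite{ST} and Kobayashi \cite{Kob} described the crossing changes between fibered links of different genus. Buck, Ishihara, Rathbun and Shimokawa \cite{BIRS} settled the case of equal genus, did the same for band surgeries, and found a new operation on fiber surfaces, the generalized Hopf banding. These results describe the edges of a graph whose vertices are fibered links. Here we find the connected components of that graph, in every $3$-manifold. A crossing change preserves the homotopy class of a link, and there turns out to be no other invariant.

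\begin{thm}\label{thm:main}
Two fibered links in $M$ are related by a sequence of crossing changes in which every intermediate link is fibered if and only if they are homotopic. Every null-homologous link in $M$ is homotopic to a fibered link.
\end{thm}

For knots the second sentence is due to Harer \cite{Har2}, and the first is the uniqueness theorem that goes with it. For example, the fibered knots in a lens space form one component, and those in the Poincar\'e sphere form nine, one for each conjugacy class of the fundamental group.

Section \ref{sec:prelim} collects definitions and quoted results. Section \ref{sec:arcs} contains the basic construction. Given a subsurface of a fiber, we plumb Hopf bands along arcs that cut it out, and show that the choice of arcs matters only up to trefoil plumbing. In Section \ref{sec:trefoil} we show that, for a fixed contact structure, the result depends only on the cobordism class of the subsurface. Here two Seifert surfaces are \emph{cobordant} if some homotopy between their boundaries joins them into a null-homologous closed surface. When $b_1(M)=0$ this says only that the boundaries are homotopic. We obtain:

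\begin{thm}\label{thm:trefoil}
Two fiber surfaces in $M$ become isotopic after positive trefoil plumbings on each if and only if they are cobordant and support isotopic contact structures. Every pair consisting of a contact structure and a cobordism class is realized by a fiber surface.
\end{thm}

In particular, a fibered knot in $S^3$ is strongly quasipositive exactly when it is stably a plumbing of positive trefoils (Corollary \ref{cor:sqp}). In Section \ref{sec:eight} we allow figure-eight plumbings as well.

\begin{thm}\label{thm:eight}
Two fiber surfaces in $M$ become isotopic after positive trefoil and figure-eight plumbings on each if and only if they are cobordant and their plane fields are homologous.
\end{thm}

The closest earlier statement is \cite[Corollary 3]{GG}, which asserts this conclusion for any two fibered knots in an integral homology sphere. In $S^3$ it agrees with Theorem \ref{thm:eight}, and we claim nothing new in that case. In every other homology sphere it is false without the homotopy hypothesis, as we explain in Section \ref{sec:eight}.

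In Section \ref{sec:band} we show that generalized Hopf bandings change the homology class of the plane field at will. In Section \ref{sec:crossing} we deal with the homology class of the fiber and prove Theorem \ref{thm:main}. The results are qualitative: we give no bound on the number of moves needed.

\section{Preliminaries}\label{sec:prelim}

\begin{convention}
\leavevmode
\begin{enumerate}[\rm(1)]
\item Links are oriented and nonempty, and their components are unordered.
\item Surfaces are compact, connected and oriented, with nonempty boundary, unless they are called closed. Arcs are properly embedded.
\item Hopf bands and trefoils are positive unless stated otherwise, and $t_\gamma$ is the right-handed Dehn twist about $\gamma$.
\end{enumerate}
\end{convention}

\subsection{Surfaces}
Write $F+H_a$ for the result of plumbing a Hopf band onto $F$ along an arc $a$. It is $F$ with one band attached, and the co-core of that band is its \emph{spanning arc}. For a family $A$ of disjoint arcs, $F+H_A$ is the result of plumbing along all of them.

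We use the following standard facts \cite{Sta,Gab,GG}. A Murasugi sum of fiber surfaces is a fiber surface, whose monodromy is the composition of the two monodromies. The sum can be made on either side of the first summand. The two results are pages of one open book, so they are isotopic. If the second summand lies in $S^3$, the sum lies in $M$, and up to isotopy it depends on that summand only through its abstract open book and the summing polygon. Plumbings along disjoint arcs commute. So do plumbings on opposite sides of a surface, even when their arcs cross.

\begin{definition}
Suppose $F_1$ is obtained from $F$ by attaching a band with spanning arc $a$, and both are fiber surfaces. We call $F_1+H_a$ a \emph{clasp plumbing} on $F$. It is a \emph{trefoil plumbing} if the first band is a positive Hopf plumbing, and a \emph{figure-eight plumbing} if the first band is a negative one. Isotopy and trefoil plumbing generate \emph{trefoil equivalence}, and $[F]$ denotes the class of $F$.
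\end{definition}

\begin{lem}\label{lem:common}
Trefoil equivalent fiber surfaces become isotopic after trefoil plumbings on each.
\end{lem}

\begin{proof}
Given two trefoil plumbings on $F$, perform them on opposite sides of $F$. The result is a trefoil plumbing on each of them. The lemma follows by induction.
\end{proof}

The next lemma is the criterion of Baader and Dehornoy \cite[Theorem 1]{BD}, with the right-veering hypothesis imposed on one arc only.

\begin{lem}\label{lem:criterion}
Let $F$ be a fiber surface with monodromy $g$. Suppose the arcs $e$, $g(e)$, $g^2(e)$ have disjoint interiors, and $g(e)$ lies strictly to the right of $e$ at both ends. Then $F$ is a trefoil plumbing on the surface obtained by cutting along $e$ and $g(e)$.
\end{lem}

\begin{proof}
Let $F'$ be $F$ cut along $e$, let $f=g(e)$, and let $\gamma$ be the curve $e\cup f$ pushed into the interior. The arc $e$ is clean and alternating, so $F=F'+H_f$, and $F'$ has monodromy $g'=t_\gamma^{-1}g$ (see \cite[Section 4.1]{BIRS}). At both ends $g^2(e)$ lies to the right of $f$, so it misses $\gamma$. Hence $g'(f)=g^2(e)$. Thus $f$ is clean and right-veering at both ends in $F'$, so it is the spanning arc of a plumbed Hopf band.
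\end{proof}

\begin{definition}
A \emph{singular surface} is a map $u\colon S\to M$ from a surface $S$, up to reparametrization. Two singular surfaces are \emph{cobordant} if there is a homotopy between their oriented boundaries which joins them into a null-homologous closed surface. A \emph{compression} of $u$ is a surgery along a non-separating simple closed curve whose image is null-homotopic.
\end{definition}

A surface retracts to a graph, so the homotopy class of $u$ is determined by the map on fundamental groups. In particular, a compression does not depend on the null-homotopy chosen.

\begin{lem}\label{lem:cobordism}
Cobordism is the equivalence relation generated by homotopy and compression.
\end{lem}

\begin{proof}
Both moves preserve the cobordism class. Conversely, suppose $S$ and $S'$ are cobordant. Since $\Omega_2(M)\cong H_2(M)$, the closed surface in the definition bounds a connected oriented $3$-manifold $V$ mapping to $M$. View $V$ as a cobordism from $S$ to $S'$ that is a product along the boundary. It has a decomposition into $1$-handles followed by $2$-handles. The middle level compresses to $S$, and also to $S'$.
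\end{proof}

\begin{lem}\label{lem:clasp}
Let $a$ be a non-separating arc in a surface $F_1\subset M$, and let $F$ be $F_1$ cut along $a$. Then $F_1+H_a$ compresses to $F$, and their boundaries differ by a crossing change. In particular, a clasp plumbing is a crossing change between fibered links with cobordant fibers.
\end{lem}

\begin{proof}
The core of the Hopf band is null-homotopic, and surgery along it gives $F$ up to homotopy. One crossing change untwists the Hopf band. Its core then bounds an embedded compressing disk, and compressing along this disk gives $F$ up to isotopy.
\end{proof}

\subsection{Contact structures}
We refer to \cite{Et2} for contact cell decompositions and ribbons of Legendrian graphs. Graphs are connected. We say that a fiber surface \emph{supports} $\xi$ if its open book supports a contact structure isotopic to $\xi$. If $\Sigma$ supports $\xi$ and $G$ is a spine of $\Sigma$, then after an isotopy $G$ is Legendrian with ribbon $\Sigma$.

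\begin{thm}[\cite{Gir,HKM}]\label{thm:relative}
Let $\Gamma$ be a Legendrian graph in $(M,\xi)$.
\begin{enumerate}[\rm(1)]
\item $\Gamma$ lies in the $1$-skeleton of a contact cell decomposition with arbitrarily small cells. The ribbon of this skeleton is a page of an open book supporting $\xi$.
\item Let $\Gamma'$ be Legendrian isotopic to $\Gamma$. Suppose $G\supset\Gamma$ and $G'\supset\Gamma'$ are Legendrian graphs whose ribbons $\Sigma$ and $\Sigma'$ are pages of open books supporting $\xi$. After Hopf plumbings on $\Sigma$ and $\Sigma'$, there is an isotopy of $M$ taking $\Sigma$ to $\Sigma'$ and the ribbon of $\Gamma$ to the ribbon of $\Gamma'$.
\end{enumerate}
\end{thm}

Part (2) is the relative Giroux correspondence of Honda, Kazez and Mati\'c \cite[Theorem 1.2 and Section 3]{HKM}, applied to the complement of a standard neighborhood of $\Gamma$. A partial open book on that complement is an open book on $M$ whose page is the ribbon of $\Gamma$ with bands attached.

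\begin{definition}
A \emph{flat graph} is a graph embedded in $M$, with an oriented plane at each vertex in which the edges leave in distinct directions. Isotopies carry these planes along. The edges have no framing.
\end{definition}

A spine of an embedded surface is a flat graph, and so is a Legendrian graph. Every flat graph is isotopic to a Legendrian one.

\begin{thm}[\cite{FT,DG}]\label{thm:FT}
Two Legendrian graphs that are isotopic as flat graphs become Legendrian isotopic after stabilizing their edges.
\end{thm}

\begin{proof}
The references treat knots, so we indicate the changes. The oriented planes at a point form a $2$-sphere, which is simply connected. So we can deform the isotopy, keeping its ends, until the plane at each vertex is the contact plane at all times. The motion of the vertices can then be followed by a Legendrian isotopy. This reduces us to graphs $\Gamma,\Gamma'$ related by an isotopy that is fixed near the vertices.

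If the isotopy is supported in a Darboux ball, the proof in \cite{FT} applies to the arcs in that ball: it realizes each Reidemeister move on fronts after adding zigzags. In general, write the isotopy as a product of isotopies supported in Darboux balls missing the vertices. After each one, replace the moved arcs by a $C^0$-close Legendrian approximation. We arrive at a graph that differs from $\Gamma'$ by a $C^0$-small isotopy. That isotopy can be supported in disjoint Darboux neighborhoods of the edges, so the local case applies once more.
\end{proof}

\section{Plumbing along systems of arcs}\label{sec:arcs}

\begin{definition}
A \emph{pair} $(\Sigma,S)$ is a fiber surface $\Sigma$ with a connected subsurface $S$ that is obtained, up to isotopy in $\Sigma$, by cutting along a family $A$ of disjoint arcs. Set
$$[\Sigma,S]=[\Sigma+H_A].$$
\end{definition}

By Lemma \ref{lem:clasp}, the fiber surface $\Sigma+H_A$ is cobordant to $S$. It is our fibered substitute for $S$. To see that its class does not depend on $A$, we use a symmetry of the $(3,3)$-torus link.

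\begin{lem}\label{lem:slide}
Let $a,b,c$ be disjoint arcs in a fiber surface $\Sigma$ which, with three arcs of $\bd\Sigma$, bound a hexagon. Then the surfaces $\Sigma+H_a+H_b$, $\Sigma+H_b+H_c$ and $\Sigma+H_c+H_a$ have a common trefoil plumbing.
\end{lem}

\begin{proof}
Let $D$ be a regular neighborhood of the hexagon. It has three sides in $\bd\Sigma$, and three \emph{free} sides parallel to $a,b,c$. The surface $D+H_a+H_b$ is a pair of pants $P$, and each of its boundary circles contains one free side. So $D$ sits in $P$ as a neighborhood of a tripod whose legs, which we label $a,b,c$, end on the three circles. The monodromy of $P$ is the product of the twists about the circles labeled $a$ and $b$. Call this open book $P_{ab}$. Then $\Sigma+H_a+H_b$ is the Murasugi sum $\Sigma*_D P_{ab}$, and likewise for the other two pairs of letters.

Let $\omega=e^{2\pi i/3}$, and let $R$ be the rotation of order three of the torus $\mathbb C/\mathbb Z[\omega]$. Its three fixed points $p,q,r$ are the vertices of a triangulation by six equilateral triangles. Remove small disks around them to get a surface $B$. Let $h$ equal $R$ away from a collar of $\bd B$, and turn back through a third of a turn across the collar. We choose the direction of $R$ so that $h^3$ is the product of the right-handed boundary twists. Then $(B,h)$ is the open book of the positive $(3,3)$-torus link: $B$ is the Milnor fiber $x^3+y^3=1$, and $R$ is $(x,y)\mapsto(\omega x,\omega y)$.

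There are three edges from $p$ to $q$, namely $e_0$, $e_1=R(e_0)$ and $e_2=R^2(e_0)$. Their complement in the torus is a disk containing $r$. Take a triangle with side $e_2$, and let $Y$ be the tripod joining its center to its corners. The rotation $\sigma$ of order three about that center commutes with $h$ and permutes the legs of $Y$ cyclically. Identify $D$ with a thin neighborhood of $Y$, and form the fiber surface $\widehat\Sigma=\Sigma*_D B$. Choose the side so that its monodromy is $g=h\circ h_\Sigma$, where $h_\Sigma$ is the monodromy of $\Sigma$.

At each end, $h(e_0)$ runs along the collar through the $120^\circ$ sector between $e_0$ and $e_1$, and in the middle it follows $e_1$. The legs of $Y$ at $p$ and $q$ make an angle of $30^\circ$ with $e_2$, so they avoid these sectors. Thus $e_0$ and $h(e_0)$ miss $D$, and $h_\Sigma$ fixes both. It follows that $g(e_0)=h(e_0)$ and $g^2(e_0)=h^2(e_0)$. The last arc runs through $240^\circ$ at each end and follows $e_2$. So Lemma \ref{lem:criterion} applies to $e_0$, both in $\widehat\Sigma$ and in $B$. Writing $B_0$ for $B$ cut along $e_0$ and $h(e_0)$, we find that $\widehat\Sigma$ is a trefoil plumbing on $\Sigma*_D B_0$, and $B$ is a trefoil plumbing on $B_0$.

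The edges $e_0$ and $e_1$ cut the torus into an annulus, and $e_2$ joins its two ends. So $B_0$ is a pair of pants, and the legs of $Y$ end on its three different boundary circles. Its monodromy is a product of boundary twists, with exponents $k,l,m$ say. Like $B$, it supports the tight structure on $S^3$, so it is right-veering \cite{HKMrv} and $k,l,m\ge0$. The first homology of this open book has order $kl+lm+mk$, which must be $1$. Hence two exponents are $1$ and the third is $0$. Since $Y$ cuts $B_0$ into a disk, $(B_0,D)$ is isomorphic to one of $P_{ab}$, $P_{bc}$, $P_{ca}$.

Finally, changing the identification of $D$ by $\sigma$ does not change $\widehat\Sigma$, but it permutes $a,b,c$ cyclically. So $\widehat\Sigma$ is a trefoil plumbing on all three surfaces.
\end{proof}

\begin{lem}\label{lem:pairs}
Let $(\Sigma,S)$ be a pair.
\begin{enumerate}[\rm(1)]
\item The class $[\Sigma,S]$ does not depend on the choice of $A$.
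\item $[\Sigma+H_\beta,S]=[\Sigma,S]$ for every arc $\beta$ in $\Sigma$.
\item If $a$ is a non-separating arc in $S$, and $S_0$ is $S$ cut along $a$, then $[\Sigma+H_a,S+H_a]=[\Sigma,S_0]$.
\item If $\alpha$ is an arc in $S$, there is a pair $(\Sigma',S')$ with $[\Sigma',S']=[\Sigma,S]$, in which $\Sigma'$ is a Hopf plumbing on $\Sigma$, and $S'$ is isotopic in $M$ to $S$ with a full twist inserted along $\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A choice of $A$ is a description of $\Sigma$ as $S$ with $1$-handles attached, and any two such descriptions differ by handle slides. So any two choices differ by arc slides (compare \cite[Section 3.1]{HKM}). An arc slide replaces $a,b\in A$ by $b,c$, where $a,b,c$ bound a hexagon missing the other arcs. Plumb along the other arcs first, and apply Lemma \ref{lem:slide}.

(2) Let $b$ be the spanning arc of the new band. Then $A\cup\{b\}$ cuts $S$ out of $\Sigma+H_\beta$. Make the plumbings along $A$ on the side opposite to $H_\beta$. Then
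$$(\Sigma+H_\beta)+H_A+H_b=(\Sigma+H_A)+H_\beta+H_b,$$
which is a trefoil plumbing on $\Sigma+H_A$.

In (3) and (4) we take $S$ to be $\Sigma$ cut along $A$, and regard $a$ and $\alpha$ as arcs of $\Sigma$ disjoint from $A$.

(3) Both sides are $[\Sigma+H_A+H_a]$.

(4) We twist by plumbing and then cutting, as in \cite{Yam} and \cite[Section 6]{BIRS}. Let $\delta$ be a small boundary-parallel arc around one endpoint of $\alpha$. Let $\Sigma'=\Sigma+H_\delta$, and let $S'$ be $\Sigma'$ cut along $A\cup\{\alpha\}$. In $S'$ the two sides of $\alpha$ are rejoined by the twisted band, as required. Plumbing along $\delta$ and $\alpha$ on opposite sides gives
$$\Sigma'+H_A+H_\alpha=(\Sigma+H_A)+H_\alpha+H_\delta.$$
On the right, $\delta$ is the spanning arc of the band $H_\alpha$. So this is a trefoil plumbing on $\Sigma+H_A$.
\end{proof}

\section{Characterization of trefoil equivalence}\label{sec:trefoil}

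Fix a contact structure $\xi$. In this section the fiber surface $\Sigma$ of every pair supports $\xi$. By Theorem \ref{thm:relative}(1), every flat graph is isotopic to a spine of $S$ for some pair $(\Sigma,S)$.

\subsection{Isotopy of the subsurface}

\begin{lem}\label{lem:isotopy}
If $S$ and $S'$ have spines that are isotopic as flat graphs, then $[\Sigma,S]=[\Sigma',S']$.
\end{lem}

\begin{proof}
Extend the spines $\Gamma,\Gamma'$ to spines of $\Sigma,\Sigma'$. After isotopies these are Legendrian with ribbons $\Sigma,\Sigma'$. If $\Gamma$ and $\Gamma'$ are Legendrian isotopic, the claim follows from Theorem \ref{thm:relative}(2) and Lemma \ref{lem:pairs}(2).

By Theorem \ref{thm:FT}, it remains to show that an edge of $\Gamma$ can be stabilized with either sign without changing the class. Apply Lemma \ref{lem:pairs}(4) to an arc $\alpha$ crossing that edge once and missing the rest of $\Gamma$. In the new pair, the edge has been pushed over a Hopf band plumbed at one end of $\alpha$. This is a Legendrian stabilization, and the two ends of $\alpha$ give the two signs \cite[Lemma 3.3]{Et1}.
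\end{proof}

So each flat graph $\Gamma$ has a class $\Phi(\Gamma)$, equal to $[\Sigma,S]$ whenever $\Gamma$ is isotopic to a spine of $S$.

\subsection{Homotopy of the subsurface}

\begin{lem}\label{lem:crossing}
A crossing change between edges of $\Gamma$ does not change $\Phi(\Gamma)$.
\end{lem}

\begin{proof}
First consider several consecutive edges leaving a vertex of a flat graph. Applying Lemma \ref{lem:pairs}(4) to an arc crossing them, we see that inserting a full twist in these edges preserves $\Phi$. This holds for every flat graph, so it holds for the inverse twist too. The pure braid group on three strands is generated by the full twists on strands $\{1,2\}$, $\{2,3\}$ and $\{1,2,3\}$. Therefore:
\begin{quote}
$(*)$ Inserting any pure braid in three consecutive edges at a vertex preserves $\Phi$.
\end{quote}

Now place the two segments $x,y$ of the crossing side by side in a small ball. Think of them as running north and south in a horizontal plane, so that the changed graph $\Gamma'$ is obtained by inserting a full twist in them to the north. Join $x$ to $y$ by a short edge $e$. Make $\Gamma\cup e$ Legendrian so that its ribbon is nearly horizontal near $e$, and choose a pair $(\Sigma,S)$ in which $S$ is this ribbon. Let $a$ be the co-core of $e$. By Lemma \ref{lem:pairs}(3),
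$$\Phi(\Gamma)=[\Sigma+H_a,S+H_a].$$

Contracting $e$ gives a spine $\Gamma^*$ of $S+H_a$, which we can describe explicitly. The segments $x$ and $y$ are pinched together at a vertex. A small unknotted loop $\ell$ leaves that vertex northward between $x$ and $y$, arches above it, and returns from the south. Thus $\Phi(\Gamma)=\Phi(\Gamma^*)$, and in the same way $\Phi(\Gamma')=\Phi(\Gamma'^*)$.

The three northward edges $x,\ell,y$ of $\Gamma^*$ are consecutive. Insert in them the pure braid in which $x$ and $y$ make the given full twist underneath $\ell$. The loop $\ell$ lifts off the twist and shrinks back, so the result is $\Gamma'^*$. Now apply $(*)$.
\end{proof}

\begin{lem}\label{lem:invariance}
The class $[\Sigma,S]$ depends only on the cobordism class of $S$.
\end{lem}

\begin{proof}
Suppose the inclusions of $S$ and $S'$ are homotopic, and choose corresponding spines. Move the vertices of one spine along the homotopy until the two spines agree near their vertices. Corresponding edges are then homotopic relative to their ends. By general position the spines differ by isotopies and crossing changes, so $[\Sigma,S]=[\Sigma',S']$.

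Every singular surface $u$ is homotopic to the inclusion of $S$ for some pair, since we can perturb $u$ on a spine to a flat graph with the right cyclic orders. So $u$ has a class $\Phi(u)=[\Sigma,S]$, depending only on its homotopy class. By Lemma \ref{lem:cobordism}, it remains to show that $\Phi$ is invariant under compression.

Let $\hat u\colon\hat S\to M$ compress to $u$ along $\gamma$. All non-separating curves in $\hat S$ are equivalent under homeomorphisms. So we can write $\hat S$ as a surface $S$ with one band attached at the ends of a non-separating arc $a\subset S$, in such a way that $\gamma$ is the union of $a$ and the core of the band. Then $u$ is homotopic to the restriction of $\hat u$ to $S_0$, the surface $S$ cut along $a$.

Choose a pair $(\Sigma,S)$ whose inclusion is homotopic to $\hat u|_S$. The inclusion of $S+H_a$ is homotopic to $\hat u$, because the two agree on $\pi_1(S)$ and both kill $\gamma$. By Lemma \ref{lem:pairs}(3),
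$$\Phi(\hat u)=[\Sigma+H_a,S+H_a]=[\Sigma,S_0]=\Phi(u).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trefoil}]
A trefoil plumbing preserves the contact structure, and by Lemma \ref{lem:clasp} it preserves the cobordism class. Conversely, let $F$ and $F'$ be cobordant fiber surfaces supporting $\xi$. Then $(F,F)$ and $(F',F')$ are pairs with no arcs, so Lemma \ref{lem:invariance} gives $[F]=[F']$. Now apply Lemma \ref{lem:common}.

Given $\xi$ and a singular surface $u$, choose a pair $(\Sigma,S)$ with $S$ homotopic to $u$. Then $\Sigma+H_A$ supports $\xi$ and is cobordant to $u$.
\end{proof}

\begin{cor}\label{cor:sqp}
A fibered knot in $S^3$ is strongly quasipositive if and only if some sequence of trefoil plumbings turns its fiber into a surface obtained from a disk by trefoil plumbings.
\end{cor}

\begin{proof}
A fibered knot is strongly quasipositive exactly when it supports the tight contact structure \cite{Hed}. Any two Seifert surfaces of knots in $S^3$ are cobordant.
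\end{proof}

\begin{rem}
The stabilization cannot be omitted. Liechti \cite[Example 10]{Lie} gives a knot whose fiber is a plumbing of four positive Hopf bands but not of two trefoil fibers.
\end{rem}

\section{Trefoil and figure-eight plumbing}\label{sec:eight}

An open book determines a homotopy class of oriented plane fields. Two plane fields are \emph{homologous} if they are homotopic outside a ball. The obstruction to this lies in $H_1(M)$, and Hopf plumbings of either sign do not change it \cite{GG}. We pass from contact structures to plane fields by the method of Giroux and Goodman.

\begin{proof}[Proof of Theorem \ref{thm:eight}]
The two conditions are necessary, by the remark just made and Lemma \ref{lem:clasp}. Suppose they hold for $F$ and $F'$.

A figure-eight plumbing is a negative Hopf plumbing followed by a positive one. Along a boundary-parallel arc, it therefore forms the connected sum of the contact structure with the one supported by the negative Hopf band. This makes the structure overtwisted, and changes its homotopy class by a generator of $\pi_3(S^2)$ \cite{GG}. Homologous plane fields lie in one orbit of $\pi_3(S^2)$. So after suitable positive numbers of such plumbings on $F$ and $F'$, the two contact structures are overtwisted and homotopic. They are then isotopic, by Eliashberg's theorem \cite{El}. The surfaces are still cobordant, and Theorem \ref{thm:trefoil} applies.
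\end{proof}

\begin{example}
The three singular fibers of the Poincar\'e sphere $\Sigma(2,3,5)$ are fibered knots. Their images in the orbifold group of the base have orders $2$, $3$ and $5$, so no two are homotopic. Hence no two have a common stabilization by trefoil and figure-eight plumbings, contrary to \cite[Corollary 3]{GG}. That paper allows the genus one fiber to be plumbed along any of its non-separating arcs, but this does not help. Such a plumbing replaces two arcs of the knot in a ball by two arcs with the same endpoints, and so preserves the homotopy class.

Any integral homology sphere other than $S^3$ has a nontrivial perfect fundamental group. By \cite{Har2} it contains non-homotopic fibered knots, so the same objection applies. The main theorem of \cite{GG}, on Hopf plumbing, is not affected.
\end{example}

\section{Generalized Hopf bandings and plane fields}\label{sec:band}

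Let $\ell$ be an immersed arc in a fiber surface $F$, with a single double point. A \emph{generalized Hopf banding} attaches a band that runs just above $\ell$ and passes over itself once \cite[Section 4.1]{BIRS}. The result is again a fiber surface \cite[Section 4.2]{BIRS}.

\begin{lem}\label{lem:shift}
Let $b$ be an oriented non-separating simple closed curve in a fiber surface $F$. There is a generalized Hopf banding of $F$ that changes the homology class of the plane field by $[b]\in H_1(M)$.
\end{lem}

\begin{proof}
Join $\bd F$ to the left side of $b$ by a path. Let $\ell$ run out along this path, once around $b$, and back, crossing itself once. Let $F_1$ be a generalized Hopf banding along $\ell$, with monodromy $h$ and spanning arc $\alpha$.

The arc $h(\alpha)$ is written out explicitly in \cite[Section 4.1]{BIRS}. It leaves $\alpha$ to the same side at both ends, and meets it in one interior point $y$. From $y$ it runs along the band to a foot, around the loop of $\ell$, and back along the band to an endpoint of $\alpha$. So the loop that joins $y$ to this endpoint along $h(\alpha)$ and returns along $\alpha$ is freely homotopic to $b^{\pm1}$.

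Let $N$ be the complementary sutured manifold of $F$, which is a product. The open book $F_1$ gives $N$ a Heegaard diagram \cite[Section 2]{HKM}. Its surface is the union of a top copy of the band and a bottom copy of $F_1$. One curve is the double of $\alpha$. The other consists of $\alpha'$ on top and $h(\alpha')$ on the bottom. Here $\alpha'$ is $\alpha$ with both endpoints moved slightly in the direction of $\bd F_1$, so that it meets $\alpha$ in one point $x$. On the bottom, the curves meet at $y$, and at one further point $x'$ near an endpoint of $\alpha$. The points $x$ and $x'$ are the corners of a bigon.

Each intersection point gives a nowhere zero vector field on $N$: take a gradient-like field for the diagram, and alter it in a ball around the flow line through the point. Extend this to $M$ by the normal field of the open book $F$.

The gradient-like field can be chosen to agree with the normal field of the open book $F_1$ outside a ball that contains the band, both critical points, and the flow line through $x$. So $x$ gives the homology class of $F_1$. An isotopy across the bigon leaves $y$ as the only intersection point. The critical points then cancel and leave the product structure on $N$, so $y$ gives the homology class of $F$.

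By \cite[Lemma 4.7]{Juh}, the two classes differ by the loop that goes from $x$ to $y$ along one curve and returns along the other. This is the loop found above, so the difference is $\varepsilon[b]$ with $\varepsilon=\pm1$. The sign depends only on the model of the band near $\ell$. As $b$ is non-separating, we can use the same model for $b$ with its orientation reversed. One of the two choices gives $+[b]$.
\end{proof}

\begin{cor}\label{cor:shift}
Starting from any fiber surface, clasp plumbings reach every homology class of plane fields.
\end{cor}

\begin{proof}
After a trefoil plumbing, $F$ has positive genus. Then non-separating curves generate $H_1(F)$, which surjects onto $H_1(M)$. Follow the banding of Lemma \ref{lem:shift} by a Hopf plumbing along its spanning arc. This is a clasp plumbing that changes the class by $[b]$. The new surface contains $F$, so the step can be repeated.
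\end{proof}

\section{Characterization of fibered links up to crossing changes}\label{sec:crossing}

When $H_2(M)\ne0$, homotopic fibered links need not have cobordant fibers. We get around this by passing through a link that fibers in two different classes. The argument uses the familiar principle that a cohomology class which is positive along a flow is represented by a cross section \cite{Fri}.

\begin{lem}\label{lem:refiber}
Let $F$ be a fiber surface and $z\in H_2(M)$. There are fiber surfaces $F_1$ and $F_1'$ with the same boundary, such that $F_1$ is trefoil equivalent to $F$, and the cycle $F_1'-F_1$ represents $z$.
\end{lem}

\begin{proof}
Fix a metric on $M$ and a closed $1$-form dual to $z$. Let $f$ be a primitive of this form on the universal cover $\widetilde M$. Then $f$ is Lipschitz, and deck transformations change it by integers.

Let $F$ support $\xi$, and make it the ribbon of a Legendrian graph $\Gamma$. Put $\Gamma$ in the $1$-skeleton of a contact cell decomposition whose cells have diameter less than $\epsilon$. Let $\Sigma$ be a thin ribbon of this skeleton. A family $A$ of co-cores of edges cuts out a copy of $F$. Set $F_1=\Sigma+H_A$, using Hopf bands of diameter less than $\epsilon$. By Lemma \ref{lem:isotopy}, $[F_1]=[F]$.

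The $2$-cells are product disks for the complement of $\Sigma$, and they cut it into balls with one suture each. Build the product structure first on these disks and then on the balls. Each interval of the product then stays in one $3$-cell. So the monodromy of $\Sigma$, lifted to $\widetilde M$ so as to fix the boundary, moves points a distance $O(\epsilon)$. The same is true of the twists about the cores of the Hopf bands, which have disjoint small supports. Hence, for small $\epsilon$, the lifted monodromy $\tilde h$ of $F_1$ satisfies
$$|f(\tilde hx)-f(x)|<\tfrac12\qquad\text{for all }x\in\widetilde F_1.$$

The preimage of the exterior of $\bd F_1$ is $\widetilde F_1\times[0,1]$ with $(x,1)$ glued to $(\tilde hx,0)$. Choose $\chi\colon[0,1]\to[0,1]$, equal to $0$ near $0$ and to $1$ near $1$, with $0\le\chi'\le2$. Set
$$\Theta(x,t)=t+(1-\chi(t))f(x)+\chi(t)f(\tilde hx)\pmod 1.$$
This respects the gluing and the deck transformations, so it descends to a map from the exterior of $\bd F_1$ to $\mathbb R/\mathbb Z$. It is a fibration, since $\bd\Theta/\bd t>0$. On the boundary tori $\Theta=t+f(x)$, which is an orientation-preserving diffeomorphism on every meridian. So $\Theta$ defines an open book with binding $\bd F_1$. The function $\Theta-t$ has the same periods as $f$, so a page $F_1'$ differs from $F_1$ by $z$.
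\end{proof}

\noindent{\bf Theorem \ref{thm:main}.} {\it Two fibered links in $M$ are related by a sequence of crossing changes in which every intermediate link is fibered if and only if they are homotopic. Every null-homologous link in $M$ is homotopic to a fibered link.}

\begin{proof}
A crossing change is a homotopy. Conversely, let $L$ and $L'$ be homotopic, with fibers $F$ and $F'$. The homotopy joins $F$ and $-F'$ into a closed surface, whose class in $H_2(M)$ we call $-z$.

Apply Lemma \ref{lem:refiber} to $F$ and $z$. Since $F_1$ is cobordant to $F$, the surface $F_1'$ is cobordant to $F'$. By Corollary \ref{cor:shift}, clasp plumbings take $F_1'$ to a fiber surface $F_2$ whose plane field is homologous to that of $F'$. It is still cobordant to $F'$. By Theorem \ref{thm:eight}, $F_2$ and $F'$ become isotopic after further clasp plumbings.

We have now passed from $L$ to $L'$ by clasp plumbings, their inverses, and one change of fiber that keeps the link fixed. By Lemma \ref{lem:clasp}, each clasp plumbing is a crossing change between fibered links.

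For the last statement, a null-homologous link bounds a singular surface. By Theorem \ref{thm:trefoil}, this surface is cobordant to a fiber surface, whose boundary is homotopic to the link.
\end{proof}

When $H_2(M)=0$, Lemma \ref{lem:refiber} is not needed, and the proof gives more.

\begin{cor}
Let $L$ and $L'$ be homotopic fibered links in a rational homology sphere. There is a fibered link from which each of $L$ and $L'$ is reached by crossing changes through fibered links, with every crossing change lowering the genus by one.\qed
\end{cor}

\end{document}
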